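# Convergence and uniqueness of exponential metrics for log-correlated Gaussian fields in arbitrary dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $D_n$ be the metric on $\mathbb R^d$, $d\ge2$, obtained by weighting Euclidean length by $e^{\xi h_n}$, where $h_n$ is the white noise approximation of a log-correlated Gaussian field. Ding, Gwynne and Zhuang proved that the rescaled metrics are tight when the distance exponent $Q(\xi)$ exceeds $\sqrt{2d}$. We prove that $2^{(1-\xi Q)n}D_n$ converges almost surely and locally uniformly whenever $Q(\xi)\ge\sqrt{2d}$. This range is optimal and includes the critical point. We also prove that weak exponential metrics are unique up to a multiplicative constant.

## 1 Introduction

The Liouville quantum gravity metric is the limit of the planar metrics obtained by exponentiating a regularized Gaussian free field. Its construction has two parts, tightness [DDDF] and uniqueness of the limit [GM]. Ding, Gwynne and Zhuang [DGZ] carried out the first part in every dimension, in the subcritical phase, and posed the second as their Problem 7.1. We solve this problem, extend both parts to the critical point, and determine the exact normalization.

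### 1.1 Definitions and main results

Fix $d\ge2$ and a smooth radial function $\mathfrak K\ge0$, supported in the ball of radius $\mathfrak r$, with $\int\mathfrak K^2=1$. Let $W$ be a white noise on $\mathbb R^d\times(0,1)$. For real $0\le m\le n$, set
$$h_{m,n}(x)=\int_{\mathbb R^d}\int_{2^{-n}}^{2^{-m}}\mathfrak K\Big(\frac{y-x}{t}\Big)t^{-\frac{d+1}2}\,W(dy,dt),\qquad D_{m,n}(x,y)=\inf_{P:x\to y}\int_Pe^{\xi h_{m,n}}\,ds,$$
where $\xi>0$. Write $h_n=h_{0,n}$, $D_n=D_{0,n}$ and $h=\lim h_n$. For a metric $Z$, we denote by $Z(x,y;U)$ the infimum of the $Z$-lengths of paths from $x$ to $y$ in $U$.

Let $U_0=(-2,2)^d$, and let $\lambda_n$ be the median of $G_n:=D_n(0,e_1;U_0)$. By [DGZ, Proposition 1.1 and Lemma 3.2], there is an exponent $Q=Q(\xi)\le1/\xi+\sqrt2$ such that
$$\text{each fixed quantile of }G_n\text{ equals }\rho^ne^{o(n)},\qquad\text{where }\rho:=2^{-(1-\xi Q)}.\tag{1.1}$$

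**Theorem 1.1.** *Suppose that $Q(\xi)\ge\sqrt{2d}$. Almost surely, as $n\to\infty$ through the integers, $\rho^{-n}D_n$ converges uniformly on compact subsets of $\mathbb R^d\times\mathbb R^d$ to a geodesic metric $D$ which induces the Euclidean topology. The sequence $\rho^{-n}\lambda_n$ converges to a constant in $(0,\infty)$. For each open set $U$, the internal metric $D(\cdot,\cdot;U)$ is determined by $h|_U$.*

In particular $\lambda_n^{-1}D_n$ converges almost surely. For $Q<\sqrt{2d}$ these metrics are not even tight [DGZ, Remark 1.3], so the range of $\xi$ cannot be enlarged in this topology. We do not treat convergence in a weaker topology for $0<Q<\sqrt{2d}$.

Following Contreras Hip and Zhuang [CZ], a *weak exponential metric* is a measurable map $g\mapsto\mathfrak D_g$ from distributions to metrics inducing the Euclidean topology. It is required to satisfy the following whenever $g$ is a whole-space log-correlated field plus a continuous function.

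1. Almost surely, $\mathfrak D_g$ is a length metric.
2. For open $U$, $\mathfrak D_g(\cdot,\cdot;U)$ is determined by $g|_U$.
3. Almost surely, $\mathfrak D_{g+f}=e^{\xi f}\cdot\mathfrak D_g$ for all continuous $f$.
4. For each $z$, almost surely $\mathfrak D_{g(\cdot+z)}=\mathfrak D_g(\cdot+z,\cdot+z)$.
5. There are constants $\mathfrak c_r$ such that the metrics $\mathfrak c_r^{-1}e^{-\xi g_r(0)}\mathfrak D_g(r\cdot,r\cdot)$ are tight for bounded $r$, and their subsequential limits are metrics inducing the Euclidean topology. Here $g_r(0)$ is the spherical average.

The field $h$ is of this type [DGZ, Remark 1.4]. In [CZ], such maps are constructed for $Q>\sqrt{2d}$ and their uniqueness is conjectured.

**Theorem 1.2.** *Suppose that $Q(\xi)\ge\sqrt{2d}$. For each weak exponential metric there is a deterministic $c>0$ such that $\mathfrak D_h=cD$ almost surely. Consequently any two weak exponential metrics agree up to a constant. Moreover, for each $r>0$ and each orthogonal matrix $O$, almost surely*
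$$\mathfrak D_g(rO\,\cdot,rO\,\cdot)=\mathfrak D_{g(rO\cdot)+Q\log r}.$$

### 1.2 Related work

In the plane, uniqueness is due to Gwynne and Miller [GM] in the subcritical phase and to Ding and Gwynne [DG1] in general. Devlin [Dev] proved almost sure convergence in the subcritical phase. Ding and Gwynne [DG3] showed that the critical metric induces the Euclidean topology; see also [Kav]. For the heat kernel approximation, [DG2] determines the normalizing constants up to polylogarithmic factors and conjectures an exact power law. Theorem 1.1 proves this power law for the approximation above, including when $d=2$. For $d\ge3$, the strongest earlier results that we know of are those of [DGZ] and [CZ].

### 1.3 Outline

**Comparison to the two-dimensional case.** As in [GM, DG1], we take two candidate metrics and consider their optimal bi-Lipschitz constants. As in [DG1], we use Cameron–Martin shifts to steer a geodesic through a thin tube. The contradiction is obtained differently. If the two constants differ, we force a geodesic of the first metric through two nearby segments along which the second metric grows at different rates. A Lipschitz curve has only a bounded total amount of such oscillation, summed over all scales. This is a form of quantitative metric differentiation (compare [AS]). A first moment bound then suffices, and confluence of geodesics is not needed.

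**Detailed outline.** Section 2 collects preliminaries. Section 3 proves a comparison between two metrics which loses only a factor $1+\varepsilon$. Its coarse-graining is modeled on [DGZ, Section 5]. Section 4 proves tightness of $\rho^{-n}D_n$ up to and including the critical point. Section 5, which is independent of Sections 3 and 4, contains the uniqueness argument. Section 6 proves the theorems.

## 2 Preliminaries

### 2.1 Basic notation

We write $B_r(x)$ for the open Euclidean ball, and $B_r=B_r(0)$. Constants $c,C$ may change from line to line.

A *cube* is a closed dyadic cube $S$ of side $2^{-j}$, and $j\ge0$ is its *generation*. Let $z_S$ be its center, and put
$$r_j=10(\mathfrak r+d)2^{-j},\qquad B_S(t)=B_{tr_j}(z_S),\qquad\mathbb A=B_6\setminus\overline{B_{1/2}},\qquad\mathbb A_S=z_S+r_j\mathbb A.$$
Then $S\subset B_S(1/10)$. We call $S$ *$L$-flat* if $r_j|\nabla h_j|\le L$ on $B_S(7)$. For a length metric $Z$, set
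$$\operatorname{dia}(Z,S)=\sup_{u,v\in\partial B_S(3)}Z(u,v;\mathbb A_S),\qquad\operatorname{cr}(Z,S)=Z(\partial B_S(1),\partial B_S(2)).$$

We use the following facts from [DGZ, Section 2]. The fields are smooth, stationary and isotropic. The metric $D_{j,n}(2^{-j}\cdot,2^{-j}\cdot)$ has the law of $2^{-j}D_{n-j}$ and is independent of $(h_i)_{i\le j}$. The variables $2^{-n}\sup_{B_{2^{-n}}}|\nabla h_n|$ have uniformly Gaussian tails.

### 2.2 Metrics

Let $\mathcal M$ be the set of length metrics on $\mathbb R^d$ which induce the Euclidean topology and have compact closed balls. All of them are geodesic. With the local uniform topology, $\mathcal M$ is a $G_\delta$ subset of $C(\mathbb R^{2d})$, hence Polish. We write $e^f\cdot Z$ for the length metric obtained by weighting $Z$-length by $e^f$.

Two metrics *agree on* a bounded open set $U$ if they give the same length to every path in $U$. Equivalently, they have the same *localization*
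$$Z_U(u,v)=\min\{Z(u,v),Z(u,\partial U)\},\qquad u,v\in U.$$
The localization depends continuously on $Z\in\mathcal M$.

**Lemma 2.1.** *(1) Consider a family of stationary random length metrics inducing the Euclidean topology, whose path lengths have a common finite range of dependence. Suppose that the family is equicontinuous in probability on compact sets, and that $1/Z(\partial B_r,\partial B_{r'})$ is tight for all $0<r<r'$. Then the family is tight in $\mathcal M$.*

*(2) Let $Z_k\to Z$ in $\mathcal M$, and let $f_k\to f$ locally uniformly. Every subsequential limit in $\mathcal M$ of $e^{f_k}\cdot Z_k$ equals $e^f\cdot Z$. If the $f_k$ are uniformly bounded, then $e^{f_k}\cdot Z_k\to e^f\cdot Z$.*

*Proof.* (1) A Peierls argument gives $Z(0,\partial B_R)\ge cR$ with probability $1-Ce^{-cR}$, uniformly over the family. Now apply the Arzelà–Ascoli theorem.

(2) Let $Z'$ be a subsequential limit. For $u,v$ close to a point $x$ and $k$ large, geodesics from $u$ to $v$ for both metrics stay close to $x$. Hence $Z'(u,v)/Z(u,v)\to e^{f(x)}$ as $u,v\to x$, which identifies $Z'$-lengths. If the $f_k$ are uniformly bounded, the sequence is relatively compact. ∎

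For compact $\mathcal K\subset\mathcal M^2$, let $\mathcal K^L$ consist of the pairs $(e^{\xi f}\cdot Z,e^{\xi f}\cdot\tilde Z)$ with $(Z,\tilde Z)\in\mathcal K$, $f$ $L$-Lipschitz and $|f|\le7L$. This set is compact by Lemma 2.1(2).

### 2.3 Good scales

For open $V\subset\mathbb R^d\times(0,1)$, let $\mathcal F(V)$ be $\sigma$-algebras which increase with $V$, are mutually independent for disjoint sets, and make $W|_V$ measurable. Unless stated otherwise, $\mathcal F(V)=\sigma(W|_V)$.

A random metric $X$ is *local at generation $j$* if each $(e^{-\xi h_j}\cdot X)_U$ is measurable with respect to $\mathcal F(B_{\mathfrak r2^{-j}}(U)\times(0,2^{-j}))$. An event is *$S$-local* if it lies in $\mathcal F\big((B_S(7)\setminus\overline{B_S(1/3)})\times(0,2^{-j})\big)$. For nested cubes whose generations are congruent modulo 5, these regions are disjoint.

**Lemma 2.2.** *For all $K,\delta>0$ there are $p,L>0$ with the following property. Let $S_1\supset\dots\supset S_N$ be cubes of generations $1,\dots,N$. Let $E_j$ be events of probability at least $1-p$ which are independent within each residue class modulo 5, for example $S_j$-local events. With probability at least $1-2^{-KN}$, for all but $\delta N$ indices $j$, the event $E_j$ occurs and $S_j$ is $L$-flat.*

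*Proof.* Let $F$ count the events that fail. Hölder's inequality over the five classes gives $\mathbb Ee^{tF}\le(1+pe^{5t})^N$. Take $t$ large and $p=e^{-5t}$ to bound $\mathbb P[F>\delta N/2]$.

The variables $\zeta_i=r_i\sup_{B_{S_i}(7)}|\nabla h_{i-1,i}|$ are i.i.d. with Gaussian tails. On $B_{S_j}(7)$ we have $r_j|\nabla h_j|\le\sum_{i\le j}2^{i-j}\zeta_i$. So at most $2L^{-1}\sum_{i\le N}\zeta_i$ cubes fail to be $L$-flat. Apply Chernoff's bound with $L$ large. ∎

Take $K=d+1$, with an event attached to every cube. By Borel–Cantelli, almost surely the conclusion then holds, for all large $N$, simultaneously for all chains meeting a given bounded set.

**Lemma 2.3.** *Let a path $P$ from $x$ to $y$ be covered by finitely many cubes of generation at least $m$. There are cubes $S_i$ among them and non-overlapping subpaths $P_i$ of $P$, with $P_i$ going from $S_i$ to $\partial B_{S_i}(3)$, such that for every $Z\in\mathcal M$,*
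$$Z(B_{10r_m}(x),B_{10r_m}(y))\le\sum_{S\in\{S_i\}}\operatorname{dia}(Z,S).$$

*Proof.* Starting at $x$, repeatedly choose a cube $S_i$ containing the current point and follow $P$ until it hits $\partial B_{S_i}(3)$. Stop when there is no such hit. The closed balls used have connected union, which contains $x$ and a point within $6r_m$ of $y$. Discard the balls contained in others. Since $d\ge2$, two remaining balls which intersect have intersecting boundaries. So the remaining spheres have connected union, and the bound follows. ∎

## 3 Comparison between two metrics

In this section we show that an inequality which holds in most cubes of a single generation holds globally, up to a factor $1+\varepsilon$. Let $\mathbb H_n$ be the union of the boundaries of the cubes of generation $n$, and let $\eta_n=r_{\lfloor n/2\rfloor}$.

**Proposition 3.1.** *Fix $\delta,\varepsilon\in(0,1)$ and a function $A:(0,1)\to(0,\infty)$. There are $L,q>0$ such that the following holds. Let $X,Y$ be random elements of $\mathcal M$, with $X$ local at all generations $j\le n$. Assume:*

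*(H1) There is $\mathcal T\subset\mathbb N$ with $|\mathcal T\cap[1,m]|\ge\delta m-1/\delta$ for all $m$, such that for each cube $S$ of generation $j\in n-\mathcal T$, the metric $Z=e^{-\xi h_j}\cdot X$ satisfies $\mathbb P[\operatorname{dia}(Z,S)>A(p)\operatorname{cr}(Z,S)]\le p$ for all $p$.*

*(H2) Each cube $S$ of generation $n$ has an event $E_S\in\mathcal F(B_S(7)\times(0,2^{-n}))$ of probability at least $1-q$ with the following property. Suppose that $E_S$ occurs and $S$ is $L$-flat. Then for every path $\pi\subset B_S(1)$ whose endpoints lie in $\mathbb H_n$ and are at least $r_n/8$ apart, there is a path $\pi'\subset B_S(2)$ with the same endpoints and $\operatorname{len}(\pi';X)\le\operatorname{len}(\pi;Y)$.*

*Then for each $T\ge1$, with probability at least $1-C2^{-n}$, where $C=C(\delta,\varepsilon,A,T)$, every path $P\subset B_T$, with endpoints $x,y$, satisfies*
$$X(B_{\eta_n}(x),B_{\eta_n}(y);B_{T+1})\le(1+\varepsilon)\operatorname{len}(P;Y).$$

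*Proof.* We may assume that $n$ is large. Let $\kappa=2+\lceil4/\delta\rceil$ and $K=4\kappa d$. Let $p,L_0$ come from Lemma 2.2 with parameters $4K$ and $1/\kappa$. Choose $N_0$ so that any $N_0$ cubes of one generation include $2\kappa$ whose balls $B_S(7)$ are disjoint.

For a large integer $M$, put
$$\ell_k=M\kappa^k,\qquad j_k=n+M-\ell_k,\qquad s_k=r_{j_k}.$$
Cubes of generation $j_k$ have *rank* $k$. The top rank $k_*$ is the largest $k$ with $j_k\ge n/2$, so $\ell_{k_*}>n/(2\kappa)$. Set $L=2M$ and $q=2^{-KM}$. Constants in Step 3 do not depend on $M$.

*Step 1: Bad cubes.* A cube of rank $0$ is bad if $E_S$ fails. A cube $S'$ of rank $k+1$ is bad if one of the following holds.

(a) More than $N_0$ bad cubes of rank $k$ meet $B_{S'}(1)$.

(b) $s_k|\nabla h_{j_{k+1},j_k}|>\ell_k$ somewhere in $B_{S'}(1)$.

(c) Some cube of rank $k$ in $S'$ has fewer than $\ell_k$ useful ancestors.

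Here an ancestor $S''$ of generation $i\in[j_{k+1}+\ell_k,j_k)$ is *useful* if $r_i|\nabla h_{j_{k+1},i}|\le L_0$ on $B_{S''}(7)$, and $\operatorname{dia}\le A(p)\operatorname{cr}$ holds at $S''$ for $e^{-\xi h_i}\cdot X$.

Badness of a cube $S$ of rank $k$ is measurable with respect to $\mathcal F(B_S(7)\times(0,2^{-j_k}))$. We claim that it has probability at most $2^{-K\ell_k}$. Assume this for rank $k$.

- By independence, (a) has probability at most $(2^{d\kappa\ell_k-K\ell_k})^{2\kappa}=2^{-3K\ell_{k+1}/2}$.
- The probability of (b) is at most $2^{d\kappa\ell_k}e^{-c\ell_k^2}$.
- The range of $i$ in (c) contains at least $(\delta(\kappa-2)-2)\ell_k\ge2\ell_k$ elements of $n-\mathcal T$. By Lemma 2.2 and scaling, (c) has probability at most $2^{(d-2K)\ell_{k+1}}$.

For large $M$, the claim follows by induction.

Thus, with probability $1-C2^{-n}$, no bad cube of rank $k_*$ meets $B_{T+2}$, and $s_{k_*}|\nabla h_{j_{k_*}}|\le\ell_{k_*}$ on $B_{T+3}$. We work on this event. All paths below stay in $B_{T+1}$.

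Suppose that $S$ has rank $k$, lies near such a path, and has no bad ancestor of higher rank. Summing the bounds from (b) shows that $S$ is $L$-flat if $k=0$. For any $k$, it shows that the useful ancestors of $S$ are $(L_0+1)$-flat, since $2\ell_{k+1}2^{-\ell_k}\le1$. Hence these ancestors satisfy
$$\operatorname{dia}(X,S'')\le C\operatorname{cr}(X,S'').\tag{3.1}$$

*Step 2: The initial path.* Let $\mathcal U_k$ be the closed $s_k/2$-neighborhood of the union of $\{x,y\}$ and all bad cubes of rank at least $k$. We construct paths $P_k$ from $x$ to $y$, and we let $\Lambda_k$ be the $X$-length of the part of $P_k$ outside $\mathcal U_k$.

Cut $P$ at its first visit to $\mathbb H_n$. After that, cut it at each first visit to $\mathbb H_n$ at distance at least $r_n/8$ from the preceding cut. Every piece stays within $r_n/4$ of its starting point. The first piece, the last piece, and the pieces starting in a bad cube of any rank lie in $\mathcal U_0$. Replace every other piece using (H2). This gives $P_0$ with $\Lambda_0\le\operatorname{len}(P;Y)$.

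*Step 3: Removing one rank.* Each point of $P_k$ in $\mathcal U_k\setminus\mathcal U_{k+1}$ lies in $B_S(1)$ for a bad cube $S$ of rank $k$. The center of $S$ is at distance at least $s_{k+1}/4$ from $x$, $y$ and all bad cubes of higher rank. Fix such an $S$, and let $S'$ be its ancestor of rank $k+1$, which is not bad.

The path $P_k$ crosses the shell $B_{S''}(2)\setminus B_{S''}(1)$ for each of the at least $\ell_k$ useful ancestors $S''$ of $S$. These shells have bounded overlap and lie in $B_{s_{k+1}/8}(z_S)$. They can meet $\mathcal U_k$ only in the neighborhoods of at most $N_0$ cubes of rank $k$, so all but boundedly many avoid $\mathcal U_k$. By (3.1), some useful ancestor $S^*$ satisfies
$$\operatorname{dia}(X,S^*)\le C\ell_k^{-1}\operatorname{len}\big(P_k\cap B_{S'}(1)\setminus\mathcal U_k;X\big).$$
The balls $B_{S'}(1)$ have bounded overlap, and each $S'$ contains at most $N_0$ cubes $S$. So these diameters sum to at most $C\Lambda_k/\ell_k$.

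For each $S$ in turn, replace the part of the current path between its first and last visits to $\overline{B_{S^*}(3)}$ by a path in $\mathbb A_{S^*}$ of length at most $2\operatorname{dia}(X,S^*)$. What remains of $P_k$ avoids $\mathcal U_k\setminus\mathcal U_{k+1}$. The resulting path $P_{k+1}$ therefore has $\Lambda_{k+1}\le(1+C/\ell_k)\Lambda_k$.

For large $M$, $\prod_k(1+C/\ell_k)\le1+\varepsilon$. Inside $B_{T+1}$, the set $\mathcal U_{k_*}$ consists only of the two balls around $x$ and $y$. This proves the proposition. ∎

## 4 Tightness up to the critical point

Throughout this section $Q\ge\gamma:=\sqrt{2d}$. Our goal is the following.

**Proposition 4.1.** *The family $\{\rho^{-n}D_n\}_{n\in[0,\infty)}$ is tight in $\mathcal M$.*

We first control distances on spheres, whose dimension $d-1$ leaves room to spare at criticality. We then bound crossings from below, identify the normalization, and prove equicontinuity. Until the last paragraph of the section, $n$ is an integer.

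### 4.1 Moment bounds

The bound $Q\le1/\xi+\sqrt2$ gives $\gamma/\xi>1$. Fix $\beta>\gamma/\xi$ such that $s:=\xi Q-\beta\xi^2/2$ satisfies $\beta s>d-1$. This is possible because $\beta s=\gamma Q-d\ge d$ at $\beta=\gamma/\xi$. Let $\|\cdot\|$ be the $L^\beta$ norm, and let $m_n=\|G_n\|$.

Tilting the measure by $e^{th_j(x)}$ shifts $h_j$ by a function with gradient $O(2^j)$. Under the tilted law, the oscillation of $h_j$ on $B_{C2^{-j}}(x)$ therefore has exponential moments of every order, bounded uniformly in $j$. In particular,
$$2^{-j}\Big\|\sup_{B_{C2^{-j}}(x)}e^{\xi h_j}\Big\|\le C'(2^{-s}\rho)^j.\tag{4.1}$$
Points with $|x-y|\le C2^{-j}$ can be joined by boundedly many steps of length exactly $2^{-j}$. So for $j\le n$,
$$\|D_n(x,y;B_{C'2^{-j}}(x))\|\le C''(2^{-s}\rho)^jm_{n-j}.\tag{4.2}$$

Given $q\in(0,1)$ and $\tau>0$, let $a_n$ be the $q$-quantile of $G_n$, and set
$$u_n=\max_{0\le i\le n}\big(\log_2(a_i/\rho^i)+\tau i\big),\qquad\bar a_n=2^{u_n-\tau n}\rho^n.$$
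Call $n$ a *record* if $\bar a_n=a_n$. The sequence $u_n$ is non-decreasing and increases only at records. By (1.1), $u_n=\tau n+o(n)$. Also $\bar a_{n-j}\le(2^\tau/\rho)^j\bar a_n$.

**Lemma 4.2.** *One can choose $q$ and $\tau$, with $\beta(s-\tau)>d-1$, so that the following hold.*

*(1) $m_n\le C\bar a_n$, and $u_n$ has bounded increments.*

*(2) Let $\Sigma$ be a sphere or a connected finite union of faces of cubes. For $j\le n$,*
$$\big\|\sup\{D_n(x,y;B_{C2^{-j}}(x)):x,y\in\Sigma,\ |x-y|\le2^{-j}\}\big\|\le C_\Sigma2^{-cj}\bar a_n.$$
*In particular, the internal diameter of $\Sigma$ in any fixed neighborhood has norm $O(\bar a_n)$.*

*(3) For $j\le n$, $\big\|\sup_{y\in\partial B_{r_j}(x)}D_n(x,y;B_{2r_j}(x))\big\|\le C2^{-cj}\bar a_n$.*

*Proof.* Fix a large $k$, and consider the two segments $[0,e_1]\pm(\mathfrak r+3)2^{-k}e_2$. Cut each into $2^k$ steps. Let $R_\pm$ be the sum of the internal $D_{k,n}$-distances of these steps, taken in translates of $2^{-k}U_0$.

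The variables $R_+$, $R_-$ and $h_k$ are independent. Moreover $\|R_\pm\|\le m_{n-k}$ and $\mathbb P[R_\pm>a_{n-k}]\le2^k(1-q)$. We use
$$\min(R_+,R_-)\le a_{n-k}+R_+\mathbf 1\{R_->a_{n-k}\},$$
and join the segments to $0$ and $e_1$ by (4.2). This gives
$$m_n\le C(2^{-s}\rho)^km_{n-k}+C_k\big(a_{n-k}+(2^k(1-q))^{1/\beta}m_{n-k}\big),$$
with $C$ independent of $k$. Choose $k$ and then $q$ so that $m_n\le C_ka_{n-k}+\frac14\rho^km_{n-k}$. If $\tau\le1/k$, induction gives $m_n\le C\bar a_{n-1}$. Since $a_n\le Cm_n$, claim (1) follows.

By (1), the right side of (4.2) is at most $C2^{-(s-\tau)j}\bar a_n$. The set $\Sigma$ has $2^{-i}$-nets of size $O(2^{(d-1)i})$. Kolmogorov's chaining over $j\le i\le n$ gives (2) with $c=s-\tau-(d-1)/\beta$. The last step of the chain is a straight segment, controlled by (4.1). Claim (3) follows from (2), scaling and (4.1). ∎

### 4.2 Distances across shells

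**Lemma 4.3.** *For $0<r<r'$, the variables $\bar a_n/D_n(\partial B_r,\partial B_{r'})$ are tight as $n$ ranges over the records.*

Steps 1 and 2 below adapt [DGZ, Lemmas 6.5, 6.6 and 6.9]. Step 3 replaces the continuity of the limit, which we do not yet know.

*Proof.* By a covering argument, we may take $r$ small and $r'=2r$. Let $\Sigma_i=\partial B_{ir}$ for $i=1,2$, and let $\Omega$ be the closed shell between these spheres.

Consider a sequence of records along which $W$ and the countably many normalized distances used below converge jointly in law, the distances taking values in $[0,\infty]$. Let $\Delta$ be the limit of $D_n(\Sigma_1,\Sigma_2)/\bar a_n$. We must show that $\Delta>0$ almost surely.

*Step 1: $\mathbb P[\Delta>0]>0$.* Let $x\in\Sigma_1$ and $y\in\Sigma_2$. We can join $0$ to $e_1$ by at most $N=N(r)$ isometric copies of $(x,y)$, with the corresponding copies of $B_{3r}$ inside $U_0$. Therefore
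$$\mathbb P[D_n(x,y;B_{3r})\ge a_n/N]\ge(1-q)/N.$$
By Lemma 4.2(2), the same bound with both constants halved holds for the distance between spherical caps of a fixed small radius around $x$ and $y$. These events are increasing in $h_n$, and Gaussian fields with non-negative covariances are positively associated [Pi]. Covering both spheres by finitely many caps proves the claim.

*Step 2: Independence.* A *cell* is a non-empty set $S\cap\Omega$, where $S$ is a cube. It is *$i$-wet* if its internal $D_n$-distance in $\Omega$ from $\Sigma_i$, divided by $\bar a_n$, has limit zero. Replacing $D_n$ by $D_{j,n}$ does not affect whether such a limit vanishes. Hence the wet cells are independent of $(h_j)_{j\ge0}$.

Let $\mathcal W_i^k$ be the family of $i$-wet cells of generation $k$, and let $E_i^k$ be its union. For a given family $\mathcal W$, we have $\mathcal W_i^k=\mathcal W$ if and only if both of the following hold:

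- $\mathcal W$ contains all cells meeting $\Sigma_i$;
- the cells reached from $\Sigma_i$ at vanishing cost by paths within $\bigcup\mathcal W$ are exactly those of $\mathcal W$.

Using $D_{j,n}$ with $j$ large, we see that $\{\mathcal W_1^k=\mathcal W\}$ and $\{\mathcal W_2^k=\mathcal W'\}$ are independent when $\bigcup\mathcal W$ and $\bigcup\mathcal W'$ are disjoint. Summing over such pairs gives
$$\mathbb P[E_1^k\cap E_2^k=\emptyset]\le\mathbb P[E_1^k\cap\Sigma_2=\emptyset]\,\mathbb P[E_2^k\cap\Sigma_1=\emptyset]\le\mathbb P[\Delta>0]^2.\tag{4.3}$$

*Step 3: Gluing.* The compact sets $E_1^k\cap E_2^k$ decrease in $k$. Suppose that they are all non-empty, and let $x$ be the lexicographically first point of their intersection. This point is independent of the fields, so $h_j(x)=o(j)$ almost surely.

The limits of $2^j\operatorname{dia}(D_{j,n},S)/\bar a_{n-j}$ are tight by Lemma 4.2(2), and they have the independence required in Lemma 2.2. So for some constants $A,L$, every point lies in infinitely many $L$-flat cubes for which this limit is at most $A$.

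For such a small cube $S\ni x$, both $\Sigma_1$ and $\Sigma_2$ are at vanishing distance from $\partial B_S(3)$. Therefore
$$\Delta\le C2^{-(\xi Q-\tau)j}e^{\xi h_j(x)},$$
which tends to zero as $j\to\infty$. Thus $\Delta>0$ implies $E_1^k\cap E_2^k=\emptyset$ for large $k$. By (4.3), $\mathbb P[\Delta>0]\le\mathbb P[\Delta>0]^2$, and Step 1 completes the proof. ∎

### 4.3 The order of the quantiles

**Lemma 4.4.** *We have $\bar a_n\asymp\rho^n$, and Lemma 4.3 holds with $n$ ranging over all integers.*

*Proof.* The interval $(k,k+m]$ contains at least $c(u_{k+m}-u_k)$ records. By Lemmas 4.2 and 4.3, the ratio $\operatorname{dia}/\operatorname{cr}$ for $D_m$, at a cube of generation $0$, is tight along the records $m$. We apply Proposition 3.1 twice.

*Upper bound.* Let $k\ge1$ be a record. Take $X=D_n$ and $Y=\Lambda D_{n+k}/\bar a_k$, with $\mathcal T$ the set of records. Then (H1) holds. By Lemma 4.3, (H2) holds with $\pi'$ a straight segment and a constant $\Lambda$ independent of $n$ and $k$. Almost surely, for large $n$ and all $1\le t<t'\le4$ with $t'-t\ge1$,
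$$D_n(\partial B_{t+\eta_n},\partial B_{t'-\eta_n})\le2\Lambda\bar a_k^{-1}D_{n+k}(\partial B_t,\partial B_{t'}).$$
Since $\sum\eta_n<\infty$, iteration gives $D_n(\partial B_1,\partial B_4)\ge c(\bar a_k/2\Lambda)^{n/k}$ with a random $c>0$. The left side has norm at most $\rho^ne^{o(n)}$, so $\bar a_k\le2\Lambda\rho^k$. As $\bar a_n/\rho^n$ decreases between records, $\bar a_n\le C\rho^n$ for all $n$.

*Lower bound.* Given $k_0\ge1$, let $k\ge k_0$ minimize $u_k-\tau k/2$. Then $\bar a_k/\rho^k\le\bar a_{k_0}/\rho^{k_0}$, and $u_{k+m}-u_k\ge\tau m/2$ for all $m$.

Take $X=D_{n+k}$, $Y=\Lambda\bar a_kD_n$ and $\mathcal T=\{m:k+m\text{ is a record}\}$. Then (H1) holds uniformly in $k$. By Lemma 4.2(2), so does (H2), with $\Lambda$ independent of $k$. The same iteration gives $D_n(\partial B_2,\partial B_3)\le C(2\Lambda\bar a_k)^{n/k}$ with a random $C$. Comparing with Lemma 4.3 yields $\rho^k\le2\Lambda\bar a_k$. Hence $\bar a_{k_0}\ge c\rho^{k_0}$.

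Now $u_n=\tau n+O(1)$, so the gaps between records are bounded. If $n-j$ is the last record up to $n$, apply Lemma 4.3 to $D_{j,n}$ by scaling, and use $D_n=e^{\xi h_j}\cdot D_{j,n}$. ∎

### 4.4 Modulus of continuity

The next lemma uses the idea, from [DG3], that a walk kept below a barrier spends little time near it.

**Lemma 4.5.** *Fix $T$ and $\beta'>\gamma/\xi$. For each cube $S$ meeting $B_T$, let $Y_S\ge0$ be independent of $(h_i)_{i\le j}$, with $\mathbb EY_S^{\beta'}\le1$. Then every chain $S_k\supset S_{k+1}\supset\cdots$ of such cubes, with $S_j$ of generation $j$, satisfies*
$$\sum_{j\ge k}2^{-\xi\gamma j}\,Y_{S_j}\sup_{B_{S_j}(1)}e^{\xi h_j}\le\Xi\,\varepsilon_k.$$
*Here $\varepsilon_k\to0$ almost surely and depends only on $W$. The variable $\Xi$ is finite, and tight uniformly over the choice of $(Y_S)$.*

*Proof.* Put
$$V_i(x)=h_i(x)-\gamma i\log2,\qquad V(S)=V_j(z_S),\qquad O_S=\sup_{B_S(1)}|h_j-h_j(z_S)|.$$
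Under $\tilde{\mathbb P}=2^{dj}e^{\gamma V(S)}\mathbb P$, the sequence $(V_i(z_S))_{i\le j}$ is a centered Gaussian random walk.

For $M\ge1$, such a walk stays below $M$ for $j$ steps and ends in $[M-\ell-1,M-\ell]$ with probability at most $CM(1+\ell)j^{-3/2}$ [Shi, Appendix A]. Combine this with the tilted moments of $O_S$, using Hölder's inequality with exponents $5/4$ and $5$. There are $O(2^{dj})$ cubes of generation $j$, and $\sum j^{-6/5}<\infty$. So for $t>0$ and $u\ge0$,
$$\sum_S\mathbb E\big[e^{(\gamma+t)(V(S)-M)+uO_S};\ V_i(z_S)\le M\ \ \forall i<j\big]\le C_{t,u}Me^{-\gamma M}.\tag{4.4}$$

Apply (4.4) with $u=\gamma+t$ to the first generation in which $\sup_SV_j>M$ for some cube. It shows that almost surely there is an $M$ for which no such generation exists. We work on this event for a fixed $M$.

By (4.4), $\sum_Se^{(\gamma+1)(V(S)+O_S)}<\infty$. So $V(S)+O_S\le M'$ for a random $M'$, and $V(S)\to-\infty$ uniformly as $j\to\infty$.

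Write $\beta'\xi=\gamma+2t$. By (4.4) again,
$$\Xi^{\beta'}:=\sum_Se^{(\gamma+t)V(S)+\beta'\xi O_S}Y_S^{\beta'}$$
has bounded expectation on our event. The $j$-th term in the lemma is at most $\Xi e^{tV(S_j)/\beta'}$. It therefore suffices to show that, for all large $\ell$, no chain contains more than $\ell^4$ cubes with $V\ge-\ell$.

Suppose that some chain does, with $\ell\ge\max(M,M')$. For a cube $S_i$ of the chain with $V(S_i)\ge-\ell$, we have $V_i\ge2V(S_i)-M'\ge-3\ell$ on $S_i$. So there is a cube $S$ with $V(S)\ge-\ell$ whose walk $V_i(z_S)$ stays below $M$ and visits $[-3\ell,M]$ at least $\ell^4$ times.

Let $N$ be the number of visits of a centered walk to this interval before it exceeds $M$. From each visit, the walk exceeds $M$ within $\ell^2$ steps with probability bounded below. Hence the expected number of such cubes is at most
$$Ce^{\gamma\ell}\,\tilde{\mathbb E}[N;N\ge\ell^4]\le C\ell^4e^{\gamma\ell-c\ell^2}.$$
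This is summable in $\ell$, which completes the proof. ∎

*Proof of Proposition 4.1.* For $S$ of generation $j\le n$, let
$$Y_S^{(n)}=1+2^j\rho^{j-n}\sum_{S'}D_{j,n}(z_S,z_{S'};B_S(1)),\tag{4.5}$$
where $S'$ ranges over the children of $S$ and the cubes of generation $j$ touching $S$. By Lemmas 4.2 and 4.4, these variables are bounded in $L^\beta$.

Let $x,y\in B_T$ with $|x-y|\le2^{-k}$, and let $n\ge k$. Join $x$ to $y$ through the centers of cubes of generations $n,\dots,k$ containing them. Since $(2\rho)^{-j}\le2^{-\xi\gamma j}$, Lemma 4.5 gives
$$\rho^{-n}D_n(x,y)\le C\,\Xi\,\varepsilon_k.\tag{4.6}$$
Together with Lemma 4.4, this verifies the hypotheses of Lemma 2.1(1) for integer $n$. They extend to real $n$, because $D_{n+t}=e^{\xi h_t}\cdot D_{t,n+t}$ for $t\in[0,1)$, and $D_{t,n+t}$ is a dilate of a copy of $D_n$. ∎

## 5 Uniqueness

In this section we prove that two local metrics for the same noise are proportional. The $\sigma$-algebras $\mathcal F(V)$ may now be larger than $\sigma(W|_V)$.

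**Definition 5.1.** Random elements $X,\tilde X$ of $\mathcal M$ form an *admissible pair* if the following hold.

- They are local at every generation, for the same $\sigma$-algebras.
- There are constants $c_j,\tilde c_j>0$ such that the pairs $(X^S,\tilde X^S)$ are tight in $\mathcal M^2$, and their law depends only on the generation of $S$. Here
$$X^S=c_j^{-1}(e^{-\xi h_j}\cdot X)(z_S+r_j\cdot,z_S+r_j\cdot),$$
and $\tilde X^S$ is defined in the same way using $\tilde c_j$.

**Proposition 5.2.** *For an admissible pair, $\tilde X=cX$ almost surely, for a deterministic constant $c>0$.*

Put $w(S)=c_je^{\xi h_j(z_S)}$. Fix $p,L$ from Lemma 2.2 with $K=d+1$ and $\delta=1/10$. For compact $\mathcal K\subset\mathcal M^2$, call $S$ *$\mathcal K$-good* if it is $L$-flat and $(X^S,\tilde X^S)$ agrees on $\mathbb A$ with a pair in $\mathcal K$. The second condition is $S$-local.

For a good cube, $w(S)^{-1}X(z_S+r_j\cdot,z_S+r_j\cdot)$ and its analog for $\tilde X$ agree on $\mathbb A$ with a pair in $\mathcal K^L$. So for some $A=A(\mathcal K)$,
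$$\operatorname{dia}(X,S)\le Aw(S),\qquad\operatorname{cr}(X,S)\ge w(S)/A,\tag{5.1}$$
and likewise for $\tilde X$. Lemma 2.2 has the following consequence.

**(G)** Suppose that $\mathbb P[(X^S,\tilde X^S)\in\mathcal K]\ge1-p$ for all generations in a set $J$. Almost surely, for each bounded set and all large $N$, the following holds whenever $J'\subset J\cap[1,N]$ and $|J'|\ge N/4$. Every point of the set lies in a $\mathcal K$-good cube with generation in $J'\cap[N/10,N]$.

### 5.1 Bi-Lipschitz equivalence and shortcuts

The two lemmas of this subsection follow the strategy of [GM] and [DG2].

**Lemma 5.3.** *The metrics $X$ and $\tilde X$ are bi-Lipschitz equivalent with deterministic constants, and $c_j\asymp\tilde c_j$.*

*Proof.* By tightness, choose $\mathcal K$ so that (G) applies with $J=\mathbb N$. Let $M_N$ be a median of $(\tilde c_j/c_j)_{j\le N}$. Cover an $X$-geodesic from $x$ to $y$ by small good cubes with $\tilde c_j/c_j\le M_N$. Lemma 2.3 and (5.1) give
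$$\tilde X(x,y)-o(1)\le A^2M_NX(x,y).$$
Symmetrically, $X(x,y)-o(1)\le A^2M_N^{-1}\tilde X(x,y)$. So $M_N$ has a subsequential limit in $(0,\infty)$, and the first claim follows. The second then follows from tightness. ∎

From now on we take $\tilde c_j=c_j$. Let $c_*X\le\tilde X\le C_*X$ be the optimal deterministic bounds. Suppose, for a contradiction, that $c_*<C_*$. Fix $c_*<c'<C'<C_*$.

For open $V\subset\mathbb A$, let $\mathcal O_-(V)$ be the set of pairs $(Z,\tilde Z)$ for which some path in $V$ has $\tilde Z$-length less than $c'$ times its $Z$-length. This condition is unchanged when both metrics are weighted by the same bounded continuous function. It is also open, because it is equivalent to
$$\tilde Z(u,v)<\min\{c'Z(u,v),\tilde Z(u,\partial V)\}\quad\text{for some }u,v\in V.$$
Define $\mathcal O_+(V)$ by exchanging the two metrics and replacing $c'$ by $1/C'$. Let $V_-=B_3\setminus\overline{B_2}$ and $V_+=B_4\setminus\overline{B_3}$.

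**Lemma 5.4.** *There are a compact set $\mathcal K\subset\mathcal O_-(V_-)\cap\mathcal O_+(V_+)$ and a set $J$ of lower density at least $1/2$ such that $\mathbb P[(X^S,\tilde X^S)\in\mathcal K]\ge1-p/2$ for all generations in $J$.*

*Proof. Step 1: Positive probability.* Take a compact $\mathcal K_0$ which has probability at least $1-p/2$ at every generation. Choose $\eta\in(0,1)$ so that, for both metrics of every pair in $\mathcal K_0^L$, each $u\in\partial B_2$ is closer to every point of $\partial B_\eta(u)$ than to $\partial\mathbb A$.

Fix $c''\in(c_*,c')$. By compactness and Lemma 2.1(2), the set $\mathcal K_0\setminus\mathcal O_-(\mathbb A)$ has an open neighborhood $\mathcal N$ in $\mathcal K_0$ such that
$$\tilde Z(u,v)\ge c''Z(u,v)\quad\text{for }(Z,\tilde Z)\in\overline{\mathcal N}^L,\ u\in\partial B_2,\ |u-v|=\eta.\tag{5.2}$$
The set $\mathcal K_1=\mathcal K_0\setminus\mathcal N$ is a compact subset of $\mathcal O_-(\mathbb A)$. We claim that it has probability at least $p/2$, except at a set of generations of upper density at most $1/4$.

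Suppose not. Then (G) applies to $\overline{\mathcal N}$ for infinitely many $N$. Apply Lemma 2.3 to an $\tilde X$-geodesic from $x$ to $y$. Each piece $P_i$ contains a segment from some $u_i\in\partial B_{S_i}(2)$ to a point $v_i$ at Euclidean distance $\eta r_j$.

By (5.2), $X(u_i,v_i)\le\tilde X(u_i,v_i)/c''$. By compactness, $\tilde X(u_i,v_i)\ge c\operatorname{dia}(\tilde X,S_i)$ with a deterministic $c>0$. So these segments have total $\tilde X$-length at least $c\tilde X(x,y)-o(1)$. Using $X\le\tilde X/c_*$ on the rest of the geodesic, we obtain
$$X(x,y)\le\Big(\frac1{c_*}-c\Big(\frac1{c_*}-\frac1{c''}\Big)\Big)\tilde X(x,y)\quad\text{for all }x,y.$$
This contradicts the optimality of $c_*$.

*Step 2: High probability.* Take $\nu$ with $(1-p/2)^\nu<p/8$. Choose $k$ so that $z_S+r_jV_-$ contains $\nu$ disjoint balls $B_{S'}(7)$, with $S'$ of generation $j+k$. Suppose that $j+k$ is not exceptional in Step 1. By independence, with probability at least $1-p/8$, one of the pairs $(X^{S'},\tilde X^{S'})$ agrees on $\mathbb A$ with a pair in $\mathcal K_1$.

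After a fixed change of coordinates, $X^S$ is $X^{S'}$ weighted by $(c_{j+k}/c_j)e^{\xi h_{j,j+k}}$. The rescaled field here has a law independent of $j$. By tightness, $c_{j+k}/c_j\asymp1$. So for a large $L'$, with probability at least $1-3p/16$, one of $\nu$ fixed rescalings of $(X^S,\tilde X^S)$ agrees on $\mathbb A$ with a pair in $\mathcal K_1^{L'}$. This condition defines a closed subset of $\mathcal O_-(V_-)$.

Argue in the same way for $\mathcal O_+(V_+)$. Intersect the two closed sets with a compact set of probability at least $1-p/8$. ∎

Fix these $\mathcal K$ and $J$. We may assume that $c_*Z\le\tilde Z\le C_*Z$ for all pairs in $\mathcal K$.

### 5.2 Forcing a geodesic to oscillate

Let $\varrho_k$ be the probability density proportional to $u\mapsto\int_{2^{-k-1}}^{2^{-k}}t^{-d}\mathfrak K(r_0u/t)\,dt$. These densities form an approximate identity. A *shift function* is a function $\psi*\varrho_k$, where $\psi$ is continuous and compactly supported in $\mathbb A$.

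Given $\alpha,\alpha'>0$ and a pair $(Z,\tilde Z)$, we say that a unit speed $Z$-geodesic $P$ *oscillates* if there is a time interval $I$ with $|I|\le1$ and $P(I)\subset\mathbb A$ such that:

(i) $I$ has two subintervals $[t,t']$ of length at least $\alpha$, with $\tilde Z(P(t),P(t'))<c'(t'-t)$ for one and $\tilde Z(P(t),P(t'))>C'(t'-t)$ for the other;

(ii) $|P(t)-P(t')|\ge\alpha'$ whenever $t,t'\in I$ and $|t-t'|\ge\alpha/2$.

**Lemma 5.5.** *There are $\alpha,\alpha'>0$ and a finite set $\Phi$ of non-positive shift functions with the following property. Let $(Y,\tilde Y)\in\mathcal M^2$ agree on $\mathbb A$ with a pair $(Y_1,\tilde Y_1)\in\mathcal K^L$. Let $x,y\notin B_6$, and suppose that some $Y$-geodesic from $x$ to $y$ meets $B_1$. Then there is $\varphi\in\Phi$ such that, for the pair $(e^{\xi\varphi}\cdot Y,e^{\xi\varphi}\cdot\tilde Y)$, every geodesic from $x$ to $y$ oscillates.*

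*Proof.* Let $\Omega=B_5\setminus\overline{B_1}$. Choose $\kappa\in(0,1)$ smaller than the distance from $\partial B_1$ to $\partial B_5$, and than the distance from $\overline\Omega$ to $\partial\mathbb A$, for every metric occurring in $\mathcal K^L$. Distances less than $\kappa$ from points of $\overline\Omega$ are then the same for $Y$ and $Y_1$, and the same for $\tilde Y$ and $\tilde Y_1$.

Let $a',b'\in\partial B_5$ be points of $\overline{B_5}$ that are $Y$-closest to $x$ and $y$, respectively. The hypothesis gives
$$Y(x,y)\ge Y(x,a')+Y(b',y)+\kappa.\tag{5.3}$$
Hence $Y_1(a',b')\ge\kappa$. The quadruples $(Y_1,\tilde Y_1,a',b')$ satisfying this inequality form a compact set. So it suffices to fix one such quadruple $(Y_0,\tilde Y_0,a,b)$ and to find $\varphi$ and $\alpha$ giving (i) throughout a neighborhood of it. Property (ii) then follows from the equicontinuity of the metrics $e^{\xi\varphi}\cdot Y_1$.

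*Step 1: An arc.* There are geodesic arcs $\pi_\pm\subset V_\pm$, with endpoints $u_\pm,v_\pm$, such that
$$\operatorname{len}(\pi_-;\tilde Y_0)<c'Y_0(u_-,v_-),\qquad C'\operatorname{len}(\pi_+;Y_0)<\tilde Y_0(u_+,v_+).\tag{5.4}$$
These inequalities survive if the arcs are shortened slightly. We claim that after such a shortening, both lie on an arc from $a$ to $b$ whose interior is in $\Omega$ and has locally finite $Y_0$-length.

Removing from $\Omega$ finitely many disjoint arcs, one of which may end on $\partial B_5$, leaves a dense connected open set. To see this, collapse $\partial B_5$ to a point and apply Alexander duality. Points of such a set are joined within it by $Y_0$-rectifiable paths. So we can run from $a$ to a point near the start of $\pi_-$, follow a short geodesic until it first hits $\pi_-$, and erase loops. In the same way, join the end of $\pi_-$ to the start of $\pi_+$, and the end of $\pi_+$ to $b$.

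Split this arc into a middle part $\Gamma_m$, containing $\pi_\pm$ in its interior, and two end parts $\Gamma_a\ni a$ and $\Gamma_b\ni b$ of $Y_0$-diameter less than $\kappa/10$. Let $\kappa_1=Y_0(\Gamma_m,\partial B_5)$, so that $0<\kappa_1<\kappa/10$. Trim the end parts so that the new endpoints $a_1,b_1$ lie in $\Omega$, within $Y_0$-distance $\kappa_1/10$ of $a,b$. The resulting arc $\Gamma\subset\Omega$ has finite length.

*Step 2: A weight.* For small $\delta>0$, put
$$\omega=\min\{1,\ \delta+Y_0(\cdot,\Gamma)/\delta\},\qquad Z_0=\omega\cdot Y_0,\qquad\tilde Z_0=\omega\cdot\tilde Y_0.$$
Let $\mathbb T,\mathbb T_a,\mathbb T_b\subset\Omega$ be the closed $2\delta$-neighborhoods of $\Gamma,\Gamma_a,\Gamma_b$ in the metric $Y_0$. The diameter of $\mathbb T$ is $O(\delta)$ for both $Z_0$ and $\tilde Z_0$.

We claim that, as $\delta\to0$, every $Z_0$-geodesic from $\mathbb T_a$ to $\mathbb T_b$ passes within $Z_0$-distance $o(\delta)$ of each point $u\in\{u_\pm,v_\pm\}$.

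Such a geodesic has $Z_0$-length $O(\delta)$, so it stays within $Y_0$-distance $O(\delta)$ of $\Gamma$. Fix a small $\varepsilon>0$. The point $u$ separates $\Gamma_a$ from $\Gamma_b$ in $\Gamma$. So for small $\delta$, the geodesic has a portion of $Y_0$-length $\varepsilon$ within $Y_0$-distance $2\varepsilon$ of $u$. Some point $z$ of this portion has $\omega(z)=O(\delta/\varepsilon)$. Therefore
$$Z_0(z,\Gamma)\le Y_0(z,\Gamma)\le\delta\omega(z)=O(\delta^2/\varepsilon).$$
The nearest point of $\Gamma$ is joined to $u$ along $\Gamma$, where $\omega=\delta$, at cost $\delta\,o_\varepsilon(1)$. This proves the claim.

We have $\omega\ge\delta$ everywhere, with equality on $\Gamma$. So (5.4) gives
$$\tilde Z_0(u_-,v_-)\le c'Z_0(u_-,v_-)-c\delta,\qquad\tilde Z_0(u_+,v_+)\ge C'Z_0(u_+,v_+)+c\delta.$$
Fix $\delta$ small. By the claim, there is $\alpha>0$ such that every $Z_0$-geodesic from $\mathbb T_a$ to $\mathbb T_b$ has two subintervals as in (i). They can be taken of length greater than $\alpha$, with endpoints in the interior of $\mathbb T$.

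By the Arzelà–Ascoli theorem, the same is true for all pairs near $(Z_0,\tilde Z_0)$. Let $\varphi=(\xi^{-1}\log\omega)*\varrho_k$, with $k$ so large that $\varphi$ is supported in $\mathbb T$. By Lemma 2.1(2), if $k$ is large enough, this property holds for $(e^{\xi\varphi}\cdot Y_1,e^{\xi\varphi}\cdot\tilde Y_1)$ whenever $(Y_1,\tilde Y_1)$ is near $(Y_0,\tilde Y_0)$.

*Step 3: The new geodesics enter at the right places.* Let $Z=e^{\xi\varphi}\cdot Y$. Travelling through $a',a_1,b_1,b'$ gives
$$Z(x,y)\le Y(x,a')+Y(b',y)+\kappa_1/2.$$
By (5.3), every $Z$-geodesic from $x$ to $y$ meets $\mathbb T$. Let $a''$ and $b''$ be its first and last points in $\mathbb T$. Since $Z(x,y)\ge Y(x,a'')+Y(b',y)$, we get
$$Y(x,a')+Y(a'',\partial B_5)\le Y(x,a'')\le Y(x,a')+\kappa_1/2.$$
So $a''$ is not within $2\delta$ of $\Gamma_m$. Nor does it lie in $\mathbb T_b$, since then $Y(a'',b')<\kappa/2$, contradicting (5.3). Thus $a''\in\mathbb T_a$, and symmetrically $b''\in\mathbb T_b$.

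For both weighted metrics, $\mathbb T$ has diameter less than $\kappa$ and is at distance at least $\kappa$ from $\partial\mathbb A$. So the segment from $a''$ to $b''$ lies in $\mathbb A$ and is a geodesic for $e^{\xi\varphi}\cdot Y_1$. Distances between points of $\mathbb T$ are unchanged when $(Y_1,\tilde Y_1)$ is replaced by $(Y,\tilde Y)$. Step 2 now gives (i). ∎

### 5.3 The total amount of oscillation

Fix $x\ne y$. Let $\mathcal H_S$ be the event that every $X$-geodesic from $x$ to $y$ oscillates, after space is rescaled by $u\mapsto(u-z_S)/r_j$ and both metrics are divided by $w(S)$.

**Lemma 5.6.** *Almost surely, $\sum_Sw(S)\mathbf 1_{\mathcal H_S}\le CX(x,y)$, with $C$ deterministic.*

*Proof.* Let $P$ be a unit speed $X$-geodesic from $x$ to $y$, extended to be constant before and after. Put
$$v(t,\ell)=\ell^{-1}\tilde X(P(t),P(t+\ell))\le C_*,\qquad E(\ell)=\int_{\mathbb R}v(t,\ell)^2\,dt\le C_*^2X(x,y).$$
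Fix $\nu=2^k$. Write $v=v(t,\ell)$ and $v_i=v(t+i\ell/\nu,\ell/\nu)$ for $0\le i<\nu$. The triangle inequality gives $v\le\nu^{-1}\sum v_i$, and therefore
$$e(t,\ell):=\frac1\nu\sum_iv_i^2-v^2\ \ge\ \frac1\nu\sum_i(v_i-v)^2.$$
Since $\int e(t,\ell)\,dt=E(\ell/\nu)-E(\ell)$, telescoping yields
$$\sum_{\ell\in2^{\mathbb Z}}\int e(t,\ell)\,dt\le kC_*^2X(x,y).\tag{5.5}$$

For $[t_1,t_2]\subset[t,t+\ell]$ we have
$$|\tilde X(P(t_1),P(t_2))-v(t_2-t_1)|\le\ell\big(\sqrt{e(t,\ell)}+4C_*/\nu\big).\tag{5.6}$$
To see this, first move $t_1,t_2$ to the grid $t+(\ell/\nu)\mathbb Z$. The upper bound then follows from the triangle inequality over the grid intervals inside $[t_1,t_2]$. The lower bound follows from the triangle inequality over those outside.

Suppose that $\mathcal H_S$ occurs, with time interval $I$. Take $\ell\in2^{\mathbb Z}$ with $2w(S)\le\ell<4w(S)$. The set of $t$ with $I\subset[t,t+\ell]$ has measure at least $w(S)$. For such $t$, property (i) and (5.6) give
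$$C'-c'\le\frac8\alpha\big(\sqrt{e(t,\ell)}+4C_*/\nu\big).$$
For a large fixed $\nu$, this implies $e(t,\ell)\ge e_0$ for a constant $e_0>0$.

Each pair $(t,\ell)$ arises from boundedly many cubes. Indeed, for $\nu\ge16/\alpha$, property (ii) provides two grid times whose images lie in $B_S(6)$ and are at Euclidean distance between $\alpha'r_j$ and $12r_j$. These two points determine $S$ up to boundedly many choices. The lemma now follows from (5.5). ∎

*Proof of Proposition 5.2.* For $\varphi=\psi*\varrho_k\in\Phi$ and a cube $S$, let
$$g_{S,\varphi}(z,t)=\frac{2^{j+k+1}}{\int\mathfrak K}\,\psi\Big(\frac{z-z_S}{r_j}\Big)\,t^{-\frac{d-1}2}\,\mathbf 1\{2^{-j-k-1}<t<2^{-j-k}\}.$$
Its $L^2$ norm does not depend on $S$, and $W(g_{S,\varphi})$ is $S$-local. Adding $g_{S,\varphi}$ to $W$ leaves $w(S)$ unchanged and adds $\varphi((\cdot-z_S)/r_j)$ to $h_{j+k+1}$.

The metrics $e^{-\xi h_{j+k+1}}\cdot X$ and $e^{-\xi h_{j+k+1}}\cdot\tilde X$ are jointly independent of the noise at times $t>2^{-j-k-1}$. We keep them fixed under the shift. The shift then weights both $X$ and $\tilde X$ by $e^{\xi\varphi((\cdot-z_S)/r_j)}$, and the Cameron–Martin formula applies.

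Choose $M$ so that $\max_\varphi|W(g_{S,\varphi})|\le M$ has probability at least $1-p/2$. Let $\mathcal G_S$ be the event that this bound holds, $S$ is $\mathcal K$-good, $x,y\notin B_S(6)$, and some $X$-geodesic from $x$ to $y$ meets $S$.

On $\mathcal G_S$, Lemma 5.5 shows that one of the $|\Phi|$ shifts produces a configuration in $\mathcal H_S$. It does not increase $X(x,y)$, because $\varphi\le0$. The Cameron–Martin density is bounded when $|W(g_{S,\varphi})|\le M$. Therefore, for every $T$,
$$\mathbb E[w(S);\mathcal G_S,\ X(x,y)\le T]\le C\,\mathbb E[w(S);\mathcal H_S,\ X(x,y)\le T].$$
Summing over $S$ and using Lemma 5.6, we find that $\sum_Sw(S)\mathbf 1_{\mathcal G_S}<\infty$ almost surely.

On the other hand, (G) remains valid for $\mathcal K$ and $J$ when the local condition $\max_\varphi|W(g_{S,\varphi})|\le M$ is added to goodness. Apply Lemma 2.3 and (5.1) to the middle third of a geodesic from $x$ to $y$. For all large $N$, we get
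$$\sum_{S\text{ of generation}\ \ge N/10}w(S)\mathbf 1_{\mathcal G_S}\ge\frac{X(x,y)}{4A}.$$
So the series diverges. This contradiction shows that $c_*=C_*$. ∎

## 6 Proofs of Theorems 1.1 and 1.2

We first prove convergence in probability with an implicit normalization. We then use Proposition 3.1 to identify the normalization and to obtain almost sure convergence.

### 6.1 Convergence in probability

For real $n$, define $b_n$ by $\mathbb E[\arctan\log(D_n(0,e_1)/b_n)]=0$. By Proposition 4.1, $b_n\asymp\rho^n$.

Take two sequences $n_k,n_k'\to\infty$. Along a subsequence, $W$ and the metrics $D_{j,n_k}/b_{n_k}$ and $D_{j,n_k'}/b_{n_k'}$, $j\ge0$, converge jointly in law. By Lemma 2.1(2), the limits have the form $e^{-\xi h_j}\cdot X$ and $e^{-\xi h_j}\cdot\tilde X$.

Let $\mathcal F(V)$ be generated by $W|_V$ and by the localizations of these limits to sets $U$ with $B_{\mathfrak r2^{-j}}(U)\times(0,2^{-j})\subset V$. Localizations are continuous, so independence for disjoint sets $V$ passes to the limit. By scaling and Proposition 4.1, the pair $(X,\tilde X)$ is admissible with $c_j=\tilde c_j=(2\rho)^{-j}$.

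Proposition 5.2 gives $\tilde X=cX$, and the definition of $b_n$ forces $c=1$. Hence $D_n/b_n$ is Cauchy in probability. It converges in probability to a limit $D^*=D^*[W]\in\mathcal M$, which is local at every generation.

For $t\ge0$, let $W^t$ be the white noise obtained from $W|_{\mathbb R^d\times(0,2^{-t})}$ by rescaling. Then
$$D_{t,n+t}(2^{-t}\cdot,2^{-t}\cdot)=2^{-t}D_n[W^t].$$
Letting $n\to\infty$ shows that $b_{n+t}/b_n$ converges. Its limit is multiplicative in $t$ and comparable to $\rho^t$, so it equals $\rho^t$. Thus
$$(e^{-\xi h_t}\cdot D^*)(2^{-t}\cdot,2^{-t}\cdot)=2^{-\xi Qt}D^*[W^t].\tag{6.1}$$

### 6.2 Proof of Theorem 1.1

*Step 1: Pointwise convergence.* Let $\theta_k=b_k/\rho^k$, and fix $\varepsilon>0$. Put $Z=\rho^{-n}D_{n+k}/b_k$. We apply Proposition 3.1 with
$$(X,Y)=(Z,(1+\varepsilon)D^*)\qquad\text{and}\qquad(X,Y)=(D^*,(1+\varepsilon)Z).$$
By tightness and (6.1), (H1) holds with $\mathcal T=\mathbb N$, uniformly in $n$ and $k$. This fixes $L$ and $q$.

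We check (H2) for all large $k$. By (6.1), at a cube of generation $n$ the pair $(e^{-\xi h_n}\cdot Z,e^{-\xi h_n}\cdot D^*)$ is a rescaled copy of $(D_k/b_k,D^*)$. With probability at least $1-q$, this copy lies in a fixed compact set $\mathcal K$ and its two components are as close as we wish. By Lemma 2.1(2), they remain close after weighting by any function allowed in $\mathcal K^L$.

Choose $\eta$ so small that, for metrics in $\mathcal K^L$, geodesics between points of $B_1$ at Euclidean distance at most $\eta$ stay in $B_2$. Cut $\pi$ into pieces of displacement $\eta$, plus one shorter piece, and replace each piece by a geodesic of the other metric. The full pieces have lengths bounded below, so the total length grows by a factor at most $1+\varepsilon$. The event that this replacement is possible for all paths and all weights depends only on lengths in $B_S(2)$. This gives (H2).

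Fix $x\ne y$. By Lemma 4.2(3), the suprema of the $Z$-distances from $x$ to $\partial B_{\eta_n}(x)$, and from $y$ to $\partial B_{\eta_n}(y)$, have norms summable in $n$. Apply the first comparison to a $D^*$-geodesic. Apply the second to a $Z$-geodesic, stopped if it leaves a large ball. By Borel–Cantelli, almost surely
$$(1+\varepsilon)^{-2}\theta_kD^*(x,y)\le\liminf_n\rho^{-n}D_n(x,y)\le\limsup_n\rho^{-n}D_n(x,y)\le(1+\varepsilon)^2\theta_kD^*(x,y).$$
This holds for all $k\ge k(\varepsilon)$. So $\theta_k\to\theta\in(0,\infty)$, and $\rho^{-n}D_n(x,y)\to D(x,y):=\theta D^*(x,y)$ almost surely.

*Step 2: Uniform convergence.* By lower semicontinuity of length and Fatou's lemma, $D^*(0,e_1;\overline{U_0})\in L^\beta$. Take $T=2\sqrt d+1$, and apply the first comparison to paths in $\overline{U_0}$.

Outside an event of probability $C2^{-n}$, this bounds $\rho^{-n}D_n(0,e_1;B_{T+1})$ by $CD^*(0,e_1;\overline{U_0})$ plus endpoint errors with summable norms. On the exceptional event, use $\|\rho^{-n}G_n\|\le C$ and Hölder's inequality. It follows that
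$$\sup_n\rho^{-n}D_n(0,e_1;B_{T+1})\in L^{\beta'}\qquad\text{for }\gamma/\xi<\beta'<\beta.$$
So Lemma 4.5 applies to the variables $\sup_{n\ge j}Y_S^{(n)}$ from (4.5). Then (4.6) holds with a single $\Xi$ for all $n\ge k$. The sequence $\rho^{-n}D_n$ is thus almost surely equicontinuous on compact sets, and Step 1 gives local uniform convergence.

*Step 3: The medians.* Almost surely, all limit points of $\rho^{-n}G_n$ lie between $D(0,e_1;\overline{U_0})$ and $D(0,e_1;U_0)$. We show that these two values are equal.

For fixed continuous $f$ and points $x,y$, the function $r\mapsto(e^f\cdot D)(x,y;rU_0)$ is monotone. So it is almost surely continuous at $r$, for all but countably many $r$. Using countable dense sets of $f,x,y$, we find $r=2^{-t}<1$ such that, almost surely,
$$(e^f\cdot D)(x,y;rU_0)=(e^f\cdot D)(x,y;r\overline{U_0})$$
for all continuous $f$ and all $x,y\in rU_0$. Take $f=-\xi h_t$ and apply (6.1) to get the claimed equality.

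Cameron–Martin shifts which are constant on $U_0$ show that the law of $D(0,e_1;U_0)$ has full support in $(0,\infty)$. So its median is unique, and $\rho^{-n}\lambda_n$ converges to it.

*Step 4: Dependence on $h$.* Let $V$ be a bounded open set with $\overline V\subset U$. Adding $g\in L^2(\mathbb R^d\times(0,1))$ to $W$ adds to $h_n$ a function $f_n$, and $f_n\to f$ in $L^2(\mathbb R^d)$. The functions $g$ with $f=0$ on $U$ form the orthogonal complement of the Gaussian space of $h|_U$.

Take such a $g$, and mollify it in space at a small scale. The corresponding functions $f_n$ then tend to zero uniformly on $\overline V$, so the mollified shift leaves $D_V$ unchanged almost surely. Cameron–Martin shifts act continuously in probability, so $g$ itself leaves $D_V$ unchanged.

A functional invariant under all shifts in a closed subspace is measurable with respect to the orthogonal complement of that subspace. Hence $D_V$ is determined by $h|_U$. Let $V$ increase to $U$. ∎

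### 6.3 Proof of Theorem 1.2

By Axiom 3, $e^{-\xi h_j}\cdot\mathfrak D_h=\mathfrak D_{h-h_j}$. So $\mathfrak D_h$ is local at every generation by Axiom 2. It is jointly stationary with $D$ by Axiom 4.

The field $(h-h_j)(r_j\cdot)$ is a whole-space log-correlated field, normalized by its average on the unit sphere, plus a continuous function. The law of this function does not depend on $j$. Axioms 3 and 5 therefore give the hypotheses of Lemma 2.1(1) for the metrics $\mathfrak c_{r_j}^{-1}\mathfrak D_{h-h_j}(r_j\cdot,r_j\cdot)$.

Together with (6.1), this shows that $(D,\mathfrak D_h)$ is an admissible pair. Proposition 5.2 gives $\mathfrak D_h=cD$.

Two weak exponential metrics are thus proportional at $h$. By Axiom 3, they are proportional at every whole-space field plus a continuous function. In the same way, (6.1) and the equivariance of $D$ under orthogonal maps give the coordinate change formula for $r\le1$. Inverting the map gives it for all $r$. ∎

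## 7 Open problems

**Problem 7.1.** For $d\ge3$ and $0<Q<\sqrt{2d}$, does $\rho^{-n}D_n$ converge in the topology on lower semicontinuous functions used in [DG1]? Lemma 2.3 relies on spheres having finite diameter, and Lemma 5.5 relies on continuity of the metric.

**Problem 7.2.** Is the limiting metric covariant under all Möbius transformations?
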